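\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{art}[thm]{}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Fpbar}{\overline{\mathbb F}_p}
\newcommand{\Fbar}{\overline F}
\newcommand{\Kbar}{\overline K}
\newcommand{\Kperf}{K^{\rm perf}}
\newcommand{\hh}{\hat h}
\newcommand{\m}{\mathfrak m}
\newcommand{\Acal}{\mathscr A}
\newcommand{\Ecal}{\mathscr E}
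\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fr}{Fr}

\title[Relative Bogomolov in positive characteristic]{The relative Bogomolov conjecture for products of elliptic curves in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The relative Bogomolov conjecture predicts that points of small N\'eron--Tate height are not dense in a subvariety of small dimension which generates an abelian scheme. We prove it for fibered products of elliptic curves over function fields of characteristic $p$, with subvarieties and bases of any dimension, and we determine the exceptions caused by the constant field. This gives positive characteristic versions of theorems of DeMarco--Mavraki and K\"uhne, and of Gao's non-degeneracy criterion for such products.
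\end{abstract}

\keywords{Canonical heights, abelian schemes, function fields, Serre--Tate parameters}
\subjclass[2020]{Primary 11G50; Secondary 11G05, 14G17, 14K15}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The N\'eron--Tate height on an abelian variety over a number field vanishes exactly at the torsion points. By the Bogomolov conjecture, proved by Ullmo \cite{Ull} and Zhang \cite{Zha}, points of small height are dense in a subvariety only if torsion points are. Over a function field, points defined over the constant field have height zero as well, and the statement has to allow for them. In this form it was proved by Gao--Habegger \cite{GH19} and Cantat--Gao--Habegger--Xie \cite{CGHX} in characteristic zero, and by Xie--Yuan \cite{XY} in general, building on work of Gubler \cite{Gub} and Yamaki \cite{Yam}.

Much less is known when the abelian variety moves in a family. Let $\Acal\to S$ be an abelian scheme over $\overline\Q$, and let $X\subset\Acal$ be a subvariety dominating $S$ whose generic fiber lies in no proper algebraic subgroup. Suppose that $\dim X$ is smaller than the relative dimension of $\Acal$. Then the torsion points of the fibers are not dense in $X$. The first cases of this are due to Masser--Zannier \cite{MZ} and the general case to Gao--Habegger \cite{GH23}. The \emph{relative Bogomolov conjecture} of Dimitrov--Gao--Habegger \cite[Conjecture 1.2]{DGH22}, which has its origin in a conjecture of Zhang \cite{ZhaICM}, asks for the same conclusion for points of small height. For fibered products of elliptic curves it was proved by DeMarco--Mavraki \cite{DM} when $X$ is a curve, following DeMarco--Wang--Ye \cite{DWY}, and by K\"uhne \cite{Kuh} in every dimension.

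These proofs use complex analysis. In higher dimension they rest on Gao's formula for the rank of the Betti map \cite{Gao}, which comes from a mixed Ax--Schanuel theorem. The same formula tells us when the height inequality of \cite[Theorem 1.6]{DGH21} applies. The Betti map is not available in characteristic $p$. There, Yuan \cite{Yua} proved a uniform Bogomolov theorem for curves in their Jacobians, and Lin--Lu--Yap \cite{LLY} recently obtained uniform height gaps for subvarieties of any dimension. These results concern subvarieties of positive dimension in a single fiber, so they do not apply when $X\to S$ is generically finite. Analogues of the theorem of Masser--Zannier for Drinfeld modules were found by Ghioca--Hsia \cite{GhH}. Our aim is to prove the analogue of K\"uhne's theorem in characteristic $p$, together with the corresponding case of Gao's criterion.

Let $k$ be an algebraically closed field of characteristic $p>0$ and let $F$ be the function field of a curve over $k$. We consider a variety $S$ over $\Fbar$, elliptic curves $\Ecal_1,\dots,\Ecal_g$ over $S$, and an abelian variety $A_0$ over $k$, which may be zero. We put
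$$\Acal=A_0\times_k\Ecal_1\times_S\dots\times_S\Ecal_g .$$
Let $\hh\colon\Acal(\Fbar)\to\R_{\ge0}$ be the sum of the N\'eron--Tate heights of the factors, using a very ample symmetric line bundle on $A_0$. For a closed subvariety $X$ of $\Acal$ and $\varepsilon\geq0$, we set
$$X(\varepsilon)=\{y\in X(\Fbar)\mid \hh(y)\le\varepsilon\}.$$

Write $(P_0,P_1,\dots,P_g)$ for the generic point of $X$, and $j_i\in\Fbar(X)$ for the $j$-invariant of $\Ecal_i$. We say that $X$ is \emph{free} if no $j_i$ lies in $k$ and if $(P_1,\dots,P_g)$ lies in no proper algebraic subgroup of its geometric fiber. Questions on small points reduce to this case, since one can move constant factors into $A_0$ and omit dependent coordinates. For free $X$, let $x_i\in\Fbar(X)$ be the $x$-coordinate of $P_i$ in the standard Weierstrass model \eqref{model} with invariant $j_i$. For $I\subset[g]=\{1,\dots,g\}$, let $X_I$ be the closure of the image of
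$$\bigl(P_0,(j_i,x_i)_{i\in I}\bigr)\colon X\dashrightarrow (A_0\times\A^{2|I|})_{\Fbar},$$
and put $d_I=\dim X_I$.

\begin{thm}\label{main}
For a free subvariety $X$ of $\Acal$, the following are equivalent:
\begin{enumerate}
\item $X(\varepsilon)$ is Zariski dense in $X$ for every $\varepsilon>0$.
\item $X(0)$ is Zariski dense in $X$.
\item There is $I\subset[g]$ such that $X_I$ is defined over $k$ and such that $d_J-d_I\ge|J|-|I|$ whenever $I\subset J\subset[g]$.
\end{enumerate}
\end{thm}

Taking $J=[g]$ in (iii) gives $d_I-|I|\le\dim X-g$. Hence we obtain the relative Bogomolov conjecture for $\Acal$, in the sense that it holds unless an unlikely situation is already present over the constant field.

\begin{cor}\label{RBC}
Let $X$ be free with $\dim X<\dim A_0+g$. Assume that no $X_I$ with $d_I<\dim A_0+|I|$ is defined over $k$. Then $X(\varepsilon)$ is not Zariski dense in $X$ for some $\varepsilon>0$.
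\end{cor}

The next consequence requires no hypothesis on $X$.

\begin{cor}\label{closure}
For every closed subvariety $X$ of $\Acal$, there is $\varepsilon>0$ such that $X(\varepsilon)$ and $X(0)$ have the same Zariski closure.
\end{cor}

We also determine when the N\'eron--Tate height dominates a Weil height. Condition (ii) below is the analogue of Gao's condition for non-degeneracy.

\begin{thm}\label{nondeg}
Let $X$ be free and quasi-projective, and let $h_X$ be the Weil height given by an immersion of $X$ into a projective space. The following are equivalent:
\begin{enumerate}
\item There are $c,c'>0$ such that $\hh\ge c\,h_X-c'$ on a dense open subset of $X$.
\item We have $\dim X\le d_I+g-|I|$ for all $I\subset[g]$.
\end{enumerate}
\end{thm}

These results are proved in Section \ref{sec small}. They extend to abelian schemes which are generically isogenous to such an $\Acal$, see Remark \ref{isogenous}. Non-constant simple factors of dimension at least two are not covered by our method.

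Everything is deduced from a statement on the growth of field degrees, Theorem \ref{criterion}. Let $K/k$ have transcendence degree $d$ and let $P_1,\dots,P_d$ be independent points on elliptic curves over $K$. The theorem says that
$$[K:k(x(nP_1),\dots,x(nP_d))]$$
grows like $n^{2d}$, provided that the functions $j_i,x_i$ with $i\in I$ have transcendence degree at least $|I|$ for every $I$. The proof has two steps. We first find an isolated point in the locus where all $P_i$ are torsion. Over $\Fpbar$ every specialization is torsion, so the issue is isolation. Near such a point, the $p^m$-th roots of $P_i$ define a pencil of formal hypersurfaces, and Serre--Tate theory shows that its base locus lies in a fiber of $(j_i,x_i)$. General members of these pencils meet properly. Kummer theory and a semicontinuity argument transfer this property to the members that are torsion loci. In the second step, we cut out the isolated point by a flag of torsion divisors and apply an averaging inequality for local heights along the flag.

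Several ingredients have precedents. The use of monodromy to vary the Betti coordinates is due to Andr\'e--Corvaja--Zannier \cite{ACZ}, and our first step is a $p$-adic counterpart of it. On a base curve, Ulmer--Voloch \cite{UV} control contacts with torsion sections by $p$-descent. The averaging inequality is taken from Hindry--Silverman \cite{HS90}. The passage from degree growth to a height inequality follows Habegger \cite{Hab} and \cite{DGH21}.

Section \ref{sec prel} collects what we need on heights and on ordinary elliptic curves. Isolated torsion points are constructed in Section \ref{sec torsion}, and the growth of degrees is established in Section \ref{sec degrees}. Section \ref{sec inequality} turns it into a height inequality, which is applied to small points in Section \ref{sec small}.

\section{Notation and preliminaries}\label{sec prel}

\subsection{Basic conventions}
All rings have characteristic $p$. For a field $K$, we denote by $\Kperf\subset\Kbar$ a perfect and an algebraic closure. A \emph{variety} is an integral separated scheme of finite type over a field. It need not be geometrically integral. A \emph{model} of a finitely generated extension $K/k$ is a variety over $k$ with function field $K$. Density refers to the Zariski topology. Until the end of Section \ref{sec degrees}, the field $k$ is arbitrary.

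\subsection{Marked curves}
Let $j$ be a function on a scheme $Y$ such that $j(j-1728)$ is invertible. Then
\begin{equation}\label{model}
E_j\colon\quad y^2+xy=x^3-\frac{36}{j-1728}\,x-\frac1{j-1728}
\end{equation}
is an elliptic curve over $Y$ with invariant $j$, see \cite[Proposition III.1.4]{Sil1}. We regard $x$ as a morphism $E_j\to\PP^1$. Over a separably closed field, an elliptic curve with invariant $j\neq0,1728$ is isomorphic to $E_j$, uniquely up to sign.

A \emph{marked curve} over $Y$ is a pair $(E_j,P)$ with $P\in E_j(Y)$. For a family $(E_i,P_i)$ of marked curves, we write $j_i$ for the invariant of $E_i$ and $x_i=x(P_i)$. For a set $I$ of indices, $j_I$ and $x_I$ are the corresponding tuples. If $P$ is a non-torsion point over a field and $n\ge1$, then $\Fp(j,x(P))$ is a finite extension of $\Fp(j,x(nP))$.

A finite family of marked curves over a field $K$ is \emph{independent} if no $j_i$ is algebraic over $\Fp$ and if $(P_i)_i$ lies in no proper algebraic subgroup of $\prod_iE_i$ over $\Kbar$. The second condition means that a relation $\sum_i\psi_i(P_i)=0$, with homomorphisms $\psi_i$ from the $E_i$ to a common elliptic curve, forces all $\psi_i$ to vanish. Independence is insensitive to field extensions. It is inherited by subfamilies and by non-zero multiples of the points. A family over a variety is independent if it is so at the generic point.

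\subsection{Heights}\label{heights}
Let $K/k$ be finitely generated of transcendence degree one. Its places $v$ are normalized by $v(K^\times)=\Z$, and $\deg v$ is the degree of the residue field over $k$. The height of $f\in K$ is
$$h(f)=\sum_v\deg v\cdot\max\{0,-v(f)\}.$$
It equals $[K:k(f)]$ if $f$ is transcendental over $k$, and it is zero otherwise. We put $h(\infty)=0$ and extend $h$ to $\PP^1(\Kbar)$ as usual. For $Q\in E_j(\Kbar)$, the N\'eron--Tate height is $\hh(Q)=\lim_nh(x(nQ))/2n^2$. There is a constant $C_0$, depending only on $p$, with
\begin{equation}\label{tate}
\Bigl|\hh(Q)-\frac{h(x(nQ))}{2n^2}\Bigr|\le\frac{C_0}{n^2}\,h(j)\qquad(n\ge1).
\end{equation}
Indeed, duplication induces an endomorphism of degree $4$ of the projective line over $\Fp[j,j^{-1},(j-1728)^{-1}]$. Hence $|h(x(2Q))-4h(x(Q))|$ is at most a fixed multiple of $h(j)$. Tate's telescoping sum gives \eqref{tate} for $n=1$, and we apply this to $nQ$.

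For $j\in K$ and a non-zero $Q\in E_j(\Kperf)$, we have the decomposition
\begin{equation}\label{local}
\hh(Q)=\sum_v\deg v\cdot\lambda_v(Q)
\end{equation}
into N\'eron local heights. Here we use that every place extends uniquely to $\Kperf$. The local heights have the following properties:
\begin{enumerate}[label=(L\arabic*)]
\item If $v(j)\ge0$, then $\lambda_v\ge0$. If $j(j-1728)$ is a unit at $v$, then $\lambda_v(Q)=\frac12\max\{0,-v(x(Q))\}$.
\item If $v(j)<0$, then Tate's uniformization gives a homomorphism $\trop_v\colon E_j(\Kperf)\to\R/\Z$ such that
$$\lambda_v(Q)\ge\tfrac12\,|v(j)|\,B_2(\trop_v(Q)).$$
\end{enumerate}
Here $B_2$ is the periodic function with $B_2(u)=u^2-u+\frac16$ on $[0,1]$. See \cite[Chapter VI, \S\S1, 2, 4]{Sil2}, where the proof of \eqref{local} applies to any field with a product formula.

\subsection{Ordinary elliptic curves}\label{ordinary}
An elliptic curve whose invariant is transcendental over $\Fp$ is ordinary. For an ordinary $E$ over a field $K$, the module $T_pE=\varprojlim E(\Kbar)[p^m]$ is free of rank one over $\Z_p$. If $K$ is finite and $a$ is the trace of Frobenius, then Frobenius acts on $T_pE$ by a unit $\alpha$ with $\alpha^2-a\alpha+|K|=0$. Thus $\alpha$ determines $a$. Moreover $\alpha\ne1$, because $1-a+|K|=|E(K)|$.

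Let $(R,\m)$ be a noetherian local ring and let $E=E_j$ be an elliptic curve over $R$ with ordinary special fiber. We denote the kernel of reduction by $\widehat E(R)$ and use the parameter $w=-x/y$. The formal group has height one, so
\begin{equation}\label{formal}
w(nQ)R=w(Q)^{p^e}R\qquad\text{for }Q\in\widehat E(R),
\end{equation}
where $p^e$ is the exact power of $p$ dividing $n\neq0$. In particular, $\widehat E(R)$ is torsion-free if $R$ is a domain. Let $\m^{[p^m]}$ be the ideal generated by the $p^m$-th powers of elements of $\m$. Then $p^m$ annihilates $\widehat E(R/\m^{[p^m]})$.

Suppose now that $R$ is a complete $\Fpbar$-algebra with residue field $\Fpbar$. Choose a generator $(\alpha_m)_m$ of the module $T_p$ of the special fiber, and lifts $\tilde\alpha_m\in E(R)$. By the previous paragraph, the points $p^m\tilde\alpha_m$ converge to a point $q\in\widehat E(R)$, and
\begin{equation}\label{ST}
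q\equiv p^m\tilde\alpha_m\pmod{\m^{[p^m]}}.
\end{equation}
This is the \emph{Serre--Tate parameter} of $E$. It determines the deformation \cite[Theorem 2.1]{Kat}, and it vanishes for the constant deformation. So if $q$ vanishes modulo a prime ideal $\mathfrak p$, then the image of $j$ in $R/\mathfrak p$ lies in $\Fpbar$.

\subsection{Transversals}\label{rado}
Let $S_1,\dots,S_g$ be finite subsets of an extension field of $k$. Consider the sets $B\subset[g]$ for which one can pick elements $f_i\in S_i$, $i\in B$, that are algebraically independent over $k$. The largest cardinality of such a set is
$$\min_{I\subset[g]}\Bigl(\trdeg_kk\Bigl(\bigcup_{i\in I}S_i\Bigr)+g-|I|\Bigr).$$
This is the defect form of Rado's theorem \cite[\S11.2]{Oxl}, applied to the matroid of algebraic independence.

\section{Isolated torsion points}\label{sec torsion}

This section is devoted to the following result, which takes the place of the computation of the Betti rank.

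\begin{prop}\label{isolated}
Let $Y$ be a variety of dimension $d$ over $k$. Let $(E_i,P_i)_{i\in[d]}$ be an independent family of marked curves over $Y$ such that
\begin{equation}\label{hall}
\trdeg_kk(j_I,x_I)\ge|I|\qquad\text{for all }I\subset[d].
\end{equation}
Then there is $N\ge1$ such that $\{NP_1=\dots=NP_d=0\}\subset Y$ has an isolated point.
\end{prop}

The proof is given at the end of the section. We start with Kummer theory at the prime $p$. The first lemma is a variant of a theorem of Ghioca \cite{Ghi}, and we prove it by the box argument of \cite{HS88}.

\begin{lem}\label{saturation}
Let $K$ be finitely generated over $\Fp$ and let $j\in K$ be transcendental over $\Fp$. Let $Q_1,\dots,Q_r\in E_j(K)$ be linearly independent over $\Z$. Let $\Lambda$ be the group of all $c\in\Q^r$ such that $\sum c_iQ_i\in E_j(\Kbar)\otimes\Q$ is the class of a point of $E_j(\Kperf)$. Then $\Lambda$ is finitely generated.
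\end{lem}

\begin{proof}
Choose a subfield $k'$ such that $j$ is a transcendence basis of $K/k'$, and use the heights of this extension. Let $b$ be the number of poles of $j$, and let $Q\in E_j(\Kperf)$ be non-torsion. By the box principle, there is $1\le n\le6^b$ such that $\trop_v(nQ)$ has distance at most $1/6$ from $0$ at every pole $v$ of $j$. Since $B_2\ge1/36$ on $[-1/6,1/6]$, we get $\hh(nQ)\ge h(j)/72$ from \eqref{local}, (L1) and (L2). Thus the quadratic form $c\mapsto\hh(\sum c_iQ_i)$ has a positive lower bound on $\Lambda\setminus\{0\}$. It follows that $\Lambda$ is discrete in $\R^r$.
\end{proof}

The next argument is modeled on the $\ell$-adic Kummer theory of \cite{Rib}.

\begin{lem}\label{kummer}
Let $K$ be finitely generated over $\Fp$ and let $(E_i,P_i)_{i\in[d]}$ be independent over $K$. Put $A=\prod E_i$, $P=(P_i)$ and $G=\Gal(\Kbar/\Kperf)$. Then there is $c\ge0$ such that, for every $m$, each $G$-orbit in $\{z\in A(\Kbar)\mid p^mz=P\}$ is stable under translation by $p^c\bigl(A(\Kbar)[p^m]\bigr)$.
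\end{lem}

\begin{proof}
The group $G$ acts on $T_pE_i$ by a character $\chi_i$. On a smooth model of $K/\Fp$ over which all $E_i$ have ordinary fibers, the $\chi_i$ are unramified, and \S\ref{ordinary} describes their values at Frobenius elements. So $\chi_i\ne1$. If $\chi_i=\chi_{i'}$, then $E_i$ and $E_{i'}$ have the same trace of Frobenius at every closed point. By Chebotarev's theorem \cite[Theorem 7]{Ser}, their rational $\ell$-adic Tate modules have the same character for $\ell\neq p$. The semisimplicity and isogeny theorems of Zarhin and Mori (see \cite{Zar}) then show that $E_i$ and $E_{i'}$ are isogenous over $K$.

Put $T=\bigoplus T_pE_i$ and $G_0=\bigcap\ker\chi_i$. Choose $z_m=(z_{i,m})_i\in A(\Kbar)$ with $z_0=P$ and $pz_{m+1}=z_m$. Then $\kappa(\sigma)=(\sigma z_m-z_m)_m$ is a continuous cocycle $G\to T$. An element $\sigma\in G_0$ translates all $p^m$-th roots of $P$ by $\kappa(\sigma)_m$. It is therefore enough to show that $\kappa(G_0)$ is open in $T$.

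The set $\kappa(G_0)$ is a closed $G$-stable subgroup of $T$. Suppose that it is not open. As $T\otimes\Q$ is a direct sum of characters, there are an index $i_0$ and a non-zero $G$-linear map $\phi\colon T\otimes\Q\to T_pE\otimes\Q$ vanishing on $\kappa(G_0)$, where $E=E_{i_0}$. Put $\chi=\chi_{i_0}$ and $I=\{i\mid\chi_i=\chi\}$. Choose $K$-isogenies $\psi_i\colon E_i\to E$ for $i\in I$. Then $\phi=\sum_{i\in I}c_i\psi_i$ with $c_i\in\Q_p$ not all zero. The points $Q_i=\psi_i(P_i)$ are linearly independent over $\Z$.

The cocycle $\xi=\phi\circ\kappa$ factors through the abelian group $G/G_0$. Pick $\gamma\in G$ with $\chi(\gamma)\ne1$. From $\xi(\sigma\gamma)=\xi(\gamma\sigma)$ we get $\xi(\sigma)=\sigma\eta-\eta$, where $\eta=\xi(\gamma)/(\chi(\gamma)-1)$. After multiplying $\phi$ by a power of $p$, we have $c_i\in\Z_p$ and $\eta=(\eta_m)_m\in T_pE$. Choose integers $c_{i,m}\equiv c_i\pmod{p^m}$. Then the point
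$$\sum_{i\in I}c_{i,m}\psi_i(z_{i,m})-\eta_m$$
is fixed by $G$, and its $p^m$-th multiple is $\sum c_{i,m}Q_i$. By Lemma \ref{saturation}, the numbers $c_{i,m}/p^m$ have a common denominator independent of $m$. This forces all $c_i$ to vanish, which is a contradiction.
\end{proof}

We will need an elementary Bertini lemma for pencils.

\begin{lem}\label{pencils}
Let $Z$ be a noetherian topological space. For $i\in[d]$, let $B_i$ be a closed subset, and let $(D_{i,a})_{a\in\Omega_i}$ be closed subsets indexed by an infinite set such that $D_{i,a}\cap D_{i,a'}\subset B_i$ for $a\ne a'$. Put $B_I=\bigcap_{i\in I}B_i$ and $B_\emptyset=Z$. Assume that $\dim B_I\le d-|I|$ for all $I\subset[d]$. Then there is $a\in\prod\Omega_i$ with $\dim\bigcap_iD_{i,a_i}\le0$.
\end{lem}

\begin{proof}
We use induction on $d$, the case $d=0$ being clear. Consider the finitely many irreducible components $C$ of the sets $B_I$ with $I\subset[d-1]$. If $C\not\subset B_d$, then $C$ lies in at most one $D_{d,a}$. So there is $D=D_{d,a_d}$ containing none of these $C$. Then
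$$\dim(B_I\cap D)\le\max\{\dim B_I-1,\ \dim B_{I\cup\{d\}}\}\le d-1-|I|$$
for all $I\subset[d-1]$, and the induction hypothesis applies to $D$.
\end{proof}

\begin{art}\label{setup}
Let $d\ge1$. Let $U$ be a smooth variety over $\Fp$ with a morphism $t\colon U\to\A^b$. Let $(E_i,P_i)_{i\in[d]}$ be an independent family of marked curves over $U$ with ordinary fibers. Put $A=E_1\times_U\dots\times_UE_d$ and $P=(P_i)\in A(U)$. We make two assumptions:
\begin{enumerate}[label=(\alph*)]
\item For every $I\subset[d]$, the fibers of $(t,j_I,x_I)$ have dimension at most $d-|I|$.
\item The set $\Sigma$ of all $s\in U(\Fpbar)$ such that $P(s)$ has order prime to $p$ is dense in $U$.
\end{enumerate}
For $s\in U(\Fpbar)$, let $(R_s,\m_s)$ be the completed local ring of $U_{\Fpbar}$ at $s$, and put
$$Z_s=\Spec R_s/(t-t(s)),\qquad \Delta_{s,m}=\Spec R_s/\m_s^{[p^m]}.$$
Let $z\in A_s(\Fpbar)$ satisfy $p^mz=P(s)$, and let $\tilde z\in A(R_s)$ be a lift of $z$. We define
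\begin{equation}\label{length}
\mu_m(z)=\operatorname{length}\bigl(\{P=p^m\tilde z\}\cap Z_s\cap \Delta_{s,m}\bigr),
\end{equation}
where the intersection is taken scheme-theoretically. By \S\ref{ordinary}, this number does not depend on the lift.
\end{art}

\begin{lem}\label{usc}
There is a finite \'etale cover $U_m\to U$ whose geometric points over $s$ are the $p^m$-th roots of $P(s)$, and which has the following properties.
\begin{enumerate}
\item The function $\mu_m$ comes from an upper semicontinuous function on $U_m$.
\item With $c$ as in Lemma \ref{kummer}, the fiber over $s$ of each connected component of $U_m$ is stable under translation by $p^c\bigl(A_s(\Fpbar)[p^m]\bigr)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\varphi$ denote the $m$-th power of the absolute Frobenius of any scheme. Put $A'=U\times_{\varphi,U}A$, with projections $\pi_1,\pi_2$. Multiplication by $p^m$ is the composition of the relative Frobenius $\Fr\colon A\to A'$ and the Verschiebung $V\colon A'\to A$. We have $\pi_2\circ\Fr=\varphi$, and $V$ is finite \'etale because the fibers are ordinary. We set $U_m=V^{-1}(P(U))$, which is a torsor under $\ker V$. Since $\Fr$ is bijective on geometric points, the geometric points of $U_m$ over $s$ are the $\Fr(z)$ with $p^mz=P(s)$.

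By Lemma \ref{kummer}, every component of $U_m$ is stable under the finite \'etale group scheme $p^c\ker V$ at the generic point of $U$. Hence it is stable everywhere, which proves (ii).

The morphism $\pi_2$ is finite and injective on geometric points. The same then holds for
$$\Psi=(\pi_2,\,t\circ\pi_1)\colon U_m\longrightarrow A\times\A^b.$$
The length of the geometric fiber of $\Psi$ through a point $y$ is the dimension of the fiber of the coherent sheaf $\Psi_*\mathcal O_{U_m}$ at $\Psi(y)$. So it is upper semicontinuous in $y$. We claim that it equals $\mu_m(z)$ at $y=\Fr(z)$.

The fiber of $\varphi\colon U\to U$ through $s$ is $\Delta_{s,m}$. Hence the fiber of $\pi_2$ through $\Fr(z)$ is the image of the unique section of $A'$ over $\Delta_{s,m}$ on which $\pi_2$ is constant with value $\varphi(z)$. This section is $\Fr\circ\tilde z$, because $\varphi\circ\tilde z$ is constant on $\Delta_{s,m}$. It meets $U_m$ in the subscheme of $\Delta_{s,m}$ where $P$ agrees with $V\circ\Fr\circ\tilde z=p^m\tilde z$. Adding the equations $t=t(s)$, we obtain the scheme in \eqref{length}.
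\end{proof}

\begin{lem}\label{bounded}
There is a constant $C$ with the following property. For every $m$, there is a dense open subset of $U$ over which $\mu_m\le C$.
\end{lem}

\begin{proof}
Fix $s\in\Sigma$. Let $\tau=(\tau_i)\in A(R_s)$ be the torsion section of order prime to $p$ which lifts $P(s)$, and put $u_i=P_i-\tau_i\in\widehat E_i(R_s)$. Let $q_i\in\widehat E_i(R_s)$ be the Serre--Tate parameter for a generator $(\alpha_{i,m})_m$ of $T_pE_{i,s}$. For $a\in\Z$, we consider the closed subschemes
$$D_{i,a}=\{u_i=aq_i\}\cap Z_s,\qquad B_i=\{u_i=q_i=0\}\cap Z_s.$$

We check the hypotheses of Lemma \ref{pencils}. Let $\mathfrak p\in D_{i,a}\cap D_{i,a'}$ with $a\ne a'$. Then $(a-a')q_i$ vanishes in the torsion-free group $\widehat E_i(R_s/\mathfrak p)$, so $\mathfrak p\in B_i$. Next let $\mathfrak p\in B_i$. By \S\ref{ordinary}, the function $j_i$ is constant modulo $\mathfrak p$. The section $P_i=\tau_i$ of the resulting constant curve is torsion of order prime to $p$, so it is constant too. Thus $B_I$ lies set-theoretically in the completion at $s$ of a fiber of $(t,j_I,x_I)$. Assumption (a) gives $\dim B_I\le d-|I|$.

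By Lemma \ref{pencils}, each coset of $p^c\Z^d$ in $\Z^d$ contains an element $a$ such that the scheme $\bigcap_iD_{i,a_i}$ has finite length. We fix one such $a$ in each coset, and let $C$ be the largest of these finitely many lengths.

Now let $m$ be given. Let $z_0$ be the $p^m$-th root of $P(s)$ of order prime to $p$. The $p^m$-th roots of $P(s)$ are the points $z_a=z_0+(a_i\alpha_{i,m})_i$ with $a\in\Z^d$. Lifting $z_0$ to a torsion section and using \eqref{ST}, we find
$$p^m\tilde z_a=\tau+(a_iq_i)_i\qquad\text{on }\Delta_{s,m}.$$
So $\mu_m(z_a)$ is the length of $\Delta_{s,m}\cap\bigcap_iD_{i,a_i}$. By Lemma \ref{usc}(ii), every connected component of $U_m$ contains the points $z_a$ for all $a$ in some coset of $p^c\Z^d$. It therefore contains a point with $\mu_m\le C$. The connected components are irreducible because $U_m$ is smooth. Hence the closed set $\{\mu_m>C\}$ is nowhere dense in $U_m$, and its image is a proper closed subset of $U$.
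\end{proof}

\begin{proof}[Proof of Proposition \ref{isolated}]
We may assume that $d\ge1$, and we are free to shrink $Y$. The data descend to a variety $Y_1$ over a finitely generated subfield $k_1$ of $k$, where the hypotheses still hold. An isolated point of the torsion locus in $Y_1$ gives one in $Y$. So we may assume that $k$ is finitely generated, with a transcendence basis $t=(t_1,\dots,t_b)$ over $\Fp$. After shrinking, $Y$ is the generic fiber of a morphism $t\colon U\to\A^b$, where $U$ is a smooth variety of dimension $d+b$ over $\Fp$, and the marked curves extend to $U$ with ordinary fibers.

We first arrange (b). Pick a closed point of $U$ and let $\beta_i\ne1$ be the value of its Frobenius element under the character $\chi_i$ of $T_pE_i$. Choose $e$ with $\beta_i\not\equiv1\pmod{p^e}$ for all $i$. By Chebotarev's theorem, there is a dense set of closed points whose Frobenius values are congruent to $\beta_i$ modulo $p^e$ for all $i$. At such a point no $E_i$ has a rational point of order $p^e$, so the value of $p^eP$ has order prime to $p$. We replace $P$ by $p^eP$. This preserves the hypotheses and gives (b).

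By \eqref{hall}, the image of $(t,j_I,x_I)$ has dimension at least $b+|I|$. So (a) holds after shrinking $U$.

Take $C$ from Lemma \ref{bounded} and $m$ with $p^m>C$. Choose $s\in\Sigma$ in the open subset given by that lemma. Let $N$ be the order of $P(s)$ and let $\tau\in A(R_s)$ be the $N$-torsion section lifting $P(s)$. As $N$ is prime to $p$, we have $\{NP=0\}=\{P=\tau\}$ in $\Spec R_s$. Let $\mathfrak a$ be the ideal of $\{P=\tau\}\cap Z_s$. For the $p^m$-th root $z$ of $P(s)$ of order prime to $p$, we get
$$\operatorname{length}R_s/(\mathfrak a+\m_s^{p^m})\le\operatorname{length}R_s/(\mathfrak a+\m_s^{[p^m]})=\mu_m(z)<p^m.$$
If $R_s/\mathfrak a$ had positive dimension, the ideals $\mathfrak a+\m_s^n$ would decrease strictly, and the left-hand side would be at least $p^m$. Hence $s$ is isolated in $\{NP=0\}\cap t^{-1}(t(s))$.

Let $W$ be an irreducible component of $\{NP=0\}\subset U$ through $s$. This locus is locally given by $d$ equations, so $\dim W\ge b$. As $t|_W$ is quasi-finite at $s$, we see that $\dim W=b$ and that $W$ dominates $\A^b$. The generic point of $W$ is then an isolated point of $\{NP=0\}\subset Y$.
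\end{proof}

\section{Canonical mixed degrees}\label{sec degrees}

In this section, $K/k$ is a finitely generated extension of transcendence degree $d$. We attach a number to any $d$ marked curves over $K$, and we show that one isolated torsion point makes it positive.

\begin{art}\label{mixed}
For $f_1,\dots,f_d\in\PP^1(K)$, we put
$$\deg(f_1,\dots,f_d)=[K:k(f_1,\dots,f_d)]$$
if the $f_i$ form a transcendence basis of $K/k$, and $\deg(f_1,\dots,f_d)=0$ otherwise. Let $\mathbf f=(f_2,\dots,f_d)$. If this tuple is algebraically independent, then $\deg(\,\cdot\,,\mathbf f)$ is the height of the function field $K/k(\mathbf f)$, and we write $\hh_{\mathbf f}$ for the associated N\'eron--Tate height. Otherwise we put $\hh_{\mathbf f}=0$. In both cases, \eqref{tate} gives
\begin{equation}\label{mixedtate}
\Bigl|\hh_{\mathbf f}(P)-\frac{\deg(x(nP),\mathbf f)}{2n^2}\Bigr|\le\frac{C_0}{n^2}\deg(j,\mathbf f)
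\end{equation}
for every marked curve $(E_j,P)$ over $K$.
\end{art}

\begin{lem}\label{limit}
Let $(E_i,P_i)_{i\in[r]}$ be marked curves over $K$ and let $f_{r+1},\dots,f_d\in\PP^1(K)$. Then the numbers
$$D(n_1,\dots,n_r)=\frac{\deg(x(n_1P_1),\dots,x(n_rP_r),f_{r+1},\dots,f_d)}{2n_1^2\cdots2n_r^2}$$
are bounded, and they converge as $\min n_i\to\infty$.
\end{lem}

\begin{proof}
Comparing \eqref{mixedtate} for $n=n_1$ and for $n=1$, we get
$$\deg(x(n_1P_1),\mathbf f)/2n_1^2\le\tfrac12\deg(x_1,\mathbf f)+2C_0\deg(j_1,\mathbf f).$$
Since $\deg$ is symmetric, boundedness follows by induction on $r$. We apply it with the function $j_1$ in place of the first marked curve. Then \eqref{mixedtate} shows that varying $n_1$ in $[n,\infty)$ changes $D$ by $O(n^{-2})$, uniformly in $n_2,\dots,n_r$. The same is true for the other variables, and convergence follows.
\end{proof}

\begin{definition}
The limit in Lemma \ref{limit} is the \emph{canonical mixed degree} $\langle P_1,\dots,P_r,f_{r+1},\dots,f_d\rangle_{K/k}$.
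\end{definition}

This is an intersection number of adelic line bundles in the sense of Yuan--Zhang \cite{YZ}, but we only need the definition above. Replacing one $P_i$ by $NP_i$ multiplies it by $N^2$. Its positivity will come from the Fej\'er kernel estimate of \cite{HS90}, which we use in the following form.

\begin{lem}\label{fejer}
Let $d=1$ and let $P\in E_j(K)$ be non-torsion. Let $v_0$ be a place at which $j(j-1728)$ is a unit and $P$ reduces to zero. Then, for every $M\ge1$,
$$M^3\,\hh(P)\ge\frac M2\deg v_0-\frac1{24}h(j).$$
\end{lem}

\begin{proof}
Put $c_m=1-\frac m{M+1}$ for $m\in[M]$. We have $\sum c_m=M/2$ and $\sum c_mm^2\le M^3$. Positivity of the Fej\'er kernel means that $\sum c_m\cos(m\theta)\ge-\frac12$. With $B_2(u)=\pi^{-2}\sum_{l\ge1}l^{-2}\cos(2\pi lu)$, this gives $\sum c_mB_2(mu)\ge-\frac1{12}$.

We now sum \eqref{local} over the points $mP$ with weights $c_m$. By (L2), the poles of $j$ contribute at least $-h(j)/24$. By (L1), we have $\lambda_{v_0}(mP)\ge1$, and all remaining terms are non-negative.
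\end{proof}

\begin{prop}\label{positive}
Let $Y$ be a model of $K/k$ and let $(E_i,P_i)_{i\in[d]}$ be marked curves over $Y$ with ordinary fibers. If $\{P_1=\dots=P_d=0\}$ has an isolated point, then $\langle P_1,\dots,P_d\rangle_{K/k}>0$.
\end{prop}

\begin{proof}
We argue by induction on $d$. For $d=0$, the number in question is $[K:k]$. Let $d\ge1$. Passing to the normalization, we may assume that $Y$ is normal. At the isolated point $s$, the functions $w(P_1),\dots,w(P_d)$ form a system of parameters of $\mathcal O_{Y,s}$. In particular $w(P_1)\ne0$, so $P_1$ is non-torsion by \eqref{formal}.

Let $Z$ be an irreducible component of $\{P_1=0\}$ through $s$. It is a prime divisor, and the induction hypothesis gives
$$\delta:=\langle P_2|_Z,\dots,P_d|_Z\rangle_{k(Z)/k}>0.$$
For $n\ge1$, put $\mathbf f=(x(nP_2),\dots,x(nP_d))$. Its entries are morphisms $Y\to\PP^1$, so they can be restricted to $Z$. Writing $\deg_Z$ for the degree in $k(Z)/k$, we claim that
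\begin{equation}\label{flag}
M^3\,\hh_{\mathbf f}(P_1)\ge\frac M2\deg_Z(\mathbf f|_Z)-\frac1{24}\deg(j_1,\mathbf f).
\end{equation}
This is obvious if $\deg_Z(\mathbf f|_Z)=0$. Otherwise $\mathbf f|_Z$ is a transcendence basis of $k(Z)/k$. Then $\mathbf f$ is algebraically independent and the valuation $\operatorname{ord}_Z$ is trivial on $k(\mathbf f)$. So $\operatorname{ord}_Z$ is a place of $K/k(\mathbf f)$ of degree $\deg_Z(\mathbf f|_Z)$, and \eqref{flag} is Lemma \ref{fejer}.

We divide \eqref{flag} by $(2n^2)^{d-1}$ and let $n\to\infty$. By \eqref{mixedtate} and Lemma \ref{limit}, we get
$$M^3\langle P_1,\dots,P_d\rangle_{K/k}\ge\frac M2\,\delta-\frac1{24}\langle P_2,\dots,P_d,j_1\rangle_{K/k}.$$
The right-hand side is positive for large $M$.
\end{proof}

\begin{thm}\label{criterion}
Let $(E_i,P_i)_{i\in[d]}$ be an independent family of marked curves over $K$. Then $\langle P_1,\dots,P_d\rangle_{K/k}>0$ if and only if
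$$\trdeg_kk(j_I,x_I)\ge|I|\qquad\text{for all }I\subset[d].$$
\end{thm}

\begin{proof}
If the inequality fails for some $I$, then the elements $x(nP_i)\in k(j_I,x_I)$ with $i\in I$ are algebraically dependent for every $n$. So the canonical mixed degree is zero. Conversely, assume all the inequalities. Choose a model over which the marked curves extend with ordinary fibers. Propositions \ref{isolated} and \ref{positive} give $N\ge1$ with
\[
N^{2d}\langle P_1,\dots,P_d\rangle_{K/k}=\langle NP_1,\dots,NP_d\rangle_{K/k}>0.\qedhere
\]
\end{proof}

\section{The height inequality}\label{sec inequality}

From now on, $k$ is algebraically closed, $F$ is the function field of a curve over $k$, and heights are those of $F/k$. The inequality of this section concerns varieties over the constant field $k$. It has no error term, which is what makes it applicable to small points.

\begin{prop}\label{inequality}
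Let $Y$ be a variety over $k$ with an independent family $(E_i,P_i)_{i\in[g]}$ of marked curves and a tuple $t=(t_1,\dots,t_l)$ of regular functions. Assume that
\begin{equation}\label{gao}
\dim Y\le\trdeg_kk(t,j_I,x_I)+g-|I|\qquad\text{for all }I\subset[g].
\end{equation}
Then for every $f\in k(Y)$, there are $c>0$ and a dense open subset $U$ of $Y$ such that
$$c\,h(f(y))\le\sum_{i=1}^g\hh(P_i(y))+\sum_{\nu=1}^lh(t_\nu(y))\qquad\text{for all }y\in U(\Fbar).$$
\end{prop}

\begin{proof}
Put $K=k(Y)$ and $d=\dim Y$. We may assume that $d\ge1$. After omitting some of the $t_\nu$, we may also assume that $t$ is algebraically independent. We apply \S\ref{rado} to the sets $\{j_i,x_i\}$ over the field $k(t)$. By \eqref{gao}, there is $B\subset[g]$ of cardinality $d-l$ such that $\trdeg_{k(t)}k(t,j_I,x_I)\ge|I|$ for all $I\subset B$. Theorem \ref{criterion} for $K/k(t)$ yields
$$\delta:=\langle(P_i)_{i\in B},t_1,\dots,t_l\rangle_{K/k}=\langle(P_i)_{i\in B}\rangle_{K/k(t)}>0.$$

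For $n\ge1$, choose a normal projective model $Y_n$ of $K/k$ on which $f$, the $t_\nu$, the $j_i$ and the $x(nP_i)$ are morphisms to $\PP^1$. For such a morphism $u$, let $[u]$ be the nef class $u^*\mathcal O(1)$. By the projection formula, $[u_1]\cdots[u_d]=\deg(u_1,\dots,u_d)$. We consider the nef $\Q$-classes
$$M_n=\frac1{2n^2}\sum_{i\in B}[x(nP_i)]+\sum_{\nu}[t_\nu],\qquad H_n=[f]+\sum_{i\in B}[j_i].$$
Products with a repeated factor vanish. So Lemma \ref{limit} shows that $M_n^d\to d!\,\delta$ and that $M_n^{d-1}H_n$ is bounded. Hence there is a rational number $c>0$ such that $M_n^d>d\,c\,M_n^{d-1}H_n$ for all large $n$. We fix such an $n$ with $C_0/n^2\le c$.

By Siu's criterion \cite[Theorem 2.2.15]{Laz}, whose proof is valid in every characteristic, the class $M_n-cH_n$ is big. Thus a positive multiple of it is represented by an effective divisor. Let $U$ be a common dense open subset of $Y$ and $Y_n$ which avoids this divisor. A point $y\in U(\Fbar)$ extends to a morphism from a smooth projective curve to $Y_n$, and the pull-back of $M_n-cH_n$ has non-negative degree. Together with \eqref{tate}, this gives
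\begin{align*}
c\,h(f(y))+c\sum_{i\in B}h(j_i(y))&\le\frac1{2n^2}\sum_{i\in B}h(x(nP_i(y)))+\sum_\nu h(t_\nu(y))\\
&\le\sum_{i\in B}\Bigl(\hh(P_i(y))+\frac{C_0}{n^2}h(j_i(y))\Bigr)+\sum_\nu h(t_\nu(y)).
\end{align*}
Since $C_0/n^2\le c$, the terms $h(j_i(y))$ can be dropped from both sides.
\end{proof}

\section{Small points}\label{sec small}

We return to the situation of the introduction and prove the results stated there.

\begin{art}\label{reduction}
The definitions of freeness, of $X_I$ and of $X(\varepsilon)$ make sense for any variety $X$ over $\Fbar$ with a morphism to $\Acal$. We prove Theorem \ref{main} in this generality. Its conditions are unchanged if we replace $X$ by a variety which is quasi-finite and dominant over $X$. The same holds for Theorem \ref{nondeg} if we pull back $h_X$.

For free $X$, we may therefore assume that the $(\Ecal_i,P_i)$ form an independent family of marked curves over $X$ and that the $x_i$ are regular. We embed $A_0$ into $\PP^l_k$ by the chosen line bundle, and we may assume that $P_0=(1:t_1:\dots:t_l)$ with regular functions $t_\nu$ on $X$. The N\'eron--Tate height $\hh_0$ of the constant abelian variety $A_0$ equals the Weil height of $\PP^l$. Hence
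\begin{equation}\label{constant}
h(t_\nu(y))\le\hh_0(P_0(y))\qquad\text{for all }y\in X(\Fbar).
\end{equation}
\end{art}

The following lemma supplies the points of small height.

\begin{lem}\label{torsion subvarieties}
Let $X$ be as in \ref{reduction}, and let $I\subset[g]$ satisfy $d_J-d_I\ge|J|-|I|$ for all $J\supset I$. Then every dense open subset $U$ of $X$ has a closed subvariety $W$ of codimension $g-|I|$ such that $W$ dominates $X_I$ and $P_i|_W$ is torsion for all $i\notin I$.
\end{lem}

\begin{proof}
Let $K_I\subset K$ be the function fields of $X_I$ and $X$. By the hypothesis and \S\ref{rado}, there are elements $f_i\in\{j_i,x_i\}$, $i\notin I$, which are algebraically independent over $K_I$. We complete them by $u_1,\dots,u_r$ to a transcendence basis of $K/K_I$. After shrinking $U$, we get a dominant morphism $U\to X_I\times\A^r$. Its generic fiber is a variety of dimension $g-|I|$ over $K_I(u_1,\dots,u_r)$, on which the marked curves with $i\notin I$ satisfy \eqref{hall}. By Proposition \ref{isolated}, it has a closed point at which these $P_i$ are torsion. We take for $W$ the closure of this point.
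\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (ii) implies (i). Assume (iii), let $U\subset X$ be dense and open, and take $W$ from Lemma \ref{torsion subvarieties}. The $k$-points of $X_I$ are dense, so some $y\in W(\Fbar)$ maps to one of them. Then $P_0(y)$ has height zero. For $i\in I$, the point $P_i(y)$ has height zero by \eqref{tate}. The remaining $P_i(y)$ are torsion. Thus $U$ meets $X(0)$, which proves (ii).

Now assume (i). Among the subsets of $[g]$ which minimize $d_I-|I|$, we choose $I$ minimal with respect to inclusion. The inequalities in (iii) hold for this $I$, and moreover
\begin{equation}\label{minimal}
d_J+|I|-|J|\ge d_I+1\qquad\text{for all }J\subsetneq I.
\end{equation}
It remains to see that $X_I$ is defined over $k$. Suppose that it is not.

For $J\subset[g]$, put $L_J=k(t,j_J,x_J)\subset\Fbar(X)$ and $e_J=\trdeg_kL_J$. Then $L_J$ is the function field of the smallest closed subvariety of $A_0\times\A^{2|J|}$ over $k$ whose base change contains $X_J$. So $e_J\ge d_J$, with equality if and only if $X_J$ is defined over $k$. We also have $e_J\le\trdeg_k\Fbar(X_J)=d_J+1$. Hence $e_I=d_I+1$, and $\Fbar$ is algebraic over $L_I$.

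Choose $f\in F\setminus k$. Let $L\subset\Fbar(X)$ be generated over $L_I$ by $f$ and by the coordinates of the $P_i$ with $i\in I$. It is a finite extension of $L_I$. Let $Y$ be a model of $L/k$ to which $f$, $t$ and these marked curves extend. Then $\dim Y=e_I=d_I+1$, and \eqref{minimal} gives
$$\dim Y\le e_J+|I|-|J|\qquad\text{for all }J\subset I.$$
So Proposition \ref{inequality} applies to $Y$ and the family indexed by $I$.

The inclusion $L\subset\Fbar(X)$ defines a dominant $k$-morphism from a dense open subset of $X$ to $Y$. On $X$, the function $f$ has the constant value $f\in\Fbar$. Pulling back the height inequality and using \eqref{constant}, we find $c>0$ such that
$$\hh(y)\ge c\,h(f)>0$$
for all $\Fbar$-points $y$ of a dense open subset of $X$. This contradicts (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{closure}]
By noetherianity, the closure of $X(\varepsilon)$ is a fixed set for all sufficiently small $\varepsilon>0$. Let $X'$ be an irreducible component of this set. Then $X'(\varepsilon)$ is dense in $X'$ for every $\varepsilon>0$, and it suffices to show that $X'(0)$ is dense.

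We may replace $X'$ by a variety which is quasi-finite and dominant over it. So we may assume that the curves $\Ecal_i$ with $j_i\in k$ are constant over $X'$, and we absorb them into $A_0$. This changes $\hh$ at most by a bounded factor. Among the remaining indices, choose a maximal set $B$ for which the marked curves are independent. For every other index $i$, a positive multiple of $P_i$ has the form $\sum_{i'\in B}\psi_{i'}(P_{i'})$ with homomorphisms $\psi_{i'}\colon\Ecal_{i'}\to\Ecal_i$, and we may assume that these are defined over $X'$.

With respect to $A_0$ and the factors indexed by $B$, the variety $X'$ is free. By Theorem \ref{main}, there is a dense set of points at which $P_0$ and the $P_{i'}$ with $i'\in B$ have height zero. At these points all other $P_i$ have height zero as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nondeg}]
We use the reductions of \ref{reduction}. Assume (ii). Let $f_1,\dots,f_r\in\Fbar(X)$ be affine coordinates of the given immersion, so that $h_X\le\sum_\mu h\circ f_\mu$ on a dense open subset. Choose $f_0\in F\setminus k$. Let $L\subset\Fbar(X)$ be generated over $k$ by $f_0,\dots,f_r$, by $t$, by the $j_i$ and by the coordinates of the $P_i$. We have
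$$\trdeg_kL=\dim X+1,\qquad\trdeg_kk(f_0,t,j_I,x_I)=d_I+1.$$
So \eqref{gao} holds on a model of $L/k$, with $(f_0,t)$ in place of $t$. We apply Proposition \ref{inequality} to $f_1,\dots,f_r$ and pull back to $X$ as above. With \eqref{constant}, this gives $c\,h_X\le\hh+h(f_0)$ on a dense open subset for some $c>0$.

Suppose that (ii) fails, and choose $I$ minimizing $d_I-|I|$. Then $\dim X-(g-|I|)>d_I$. For a dense open subset $U$ of $X$, take $W\subset U$ from Lemma \ref{torsion subvarieties}. Since $\dim W>d_I$, some fiber of $W\to X_I$ contains a curve. On this curve $\hh$ is constant, whereas $h_X$ is unbounded. So (i) fails.
\end{proof}

\begin{ex}
Let $p$ be odd and $a\in\Fbar\setminus k$. Let $P_a(\lambda)$ be a point with first coordinate $a$ on the Legendre curve $y^2=x(x-1)(x-\lambda)$. Let $S$ be a proper closed subvariety of $(\A^1_{\Fbar}\setminus\{0,1\})^g$. Assume that the coordinates $\lambda_i$ are non-constant on $S$ and define pairwise non-isogenous curves at the geometric generic point. We claim that, for some $\varepsilon>0$, the set
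$$\Bigl\{\lambda\in S(\Fbar)\Bigm|\sum_{i=1}^g\hh(P_a(\lambda_i))\le\varepsilon\Bigr\}$$
is not dense in $S$. Indeed, $a$ and $\lambda_i$ are algebraically independent over $\Fp$, so $P_a(\lambda_i)$ is non-torsion. Hence these points define a free subvariety $X$ of dimension less than $g$. For $I\neq\emptyset$, the element $a$ is algebraic over $k(j_I,x_I)$, so $X_I$ is not defined over $k$. The claim follows from Corollary \ref{RBC}.
\end{ex}

\begin{rem}\label{isogenous}
Let $\Acal'\to S$ be an abelian scheme whose geometric generic fiber is isogenous to a product of elliptic curves and an abelian variety defined over $k$. After a quasi-finite dominant base change, there is an isogeny from $\Acal'$ to an abelian scheme $\Acal$ as above. Over a dense open subset of the base, the N\'eron--Tate height of any symmetric relatively ample line bundle on $\Acal'$ lies between two positive multiples of the pull-back of $\hh$. So a subvariety of $\Acal'$ which dominates $S$ has dense small points if and only if its image in $\Acal$ does, and the results above apply to it.
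\end{rem}

\end{document}
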